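\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\def \bE {\mathbb E}
\def \bQ {\mathbb Q}
\def \bR {\mathbb R}
\def \bT {\mathbb T}
\def \bZ {\mathbb Z}
\def \cE {\mathcal E}
\def \cG {\mathcal G}
\def \cL {\mathcal L}
\def \cP {\mathcal P}
\def \cR {\mathcal R}
\def \cT {\mathcal T}
\def \cV {\mathcal V}
\def \cZ {\mathcal Z}
\def \one {\mathbf 1}
\def \eps {\varepsilon}
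\def \vp {\varphi}

\begin{document}

\title{A hydrodynamic limit for two-dimensional \\ stochastic heat equations in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract} We study the stochastic heat equation on a two-dimensional discrete torus of side $N$, with a nonlinear term that is periodic in the unknown and i.i.d.\ from site to site. This includes the dynamical sine-Gordon model, with or without random phases. We treat weak potentials for every $\beta^2>8\pi$, and potentials of any fixed size at high temperature. For almost every environment, the diffusively rescaled solution converges to the solution of $\partial_th=m(\nabla h)\dv\sigma'(\nabla h)$, where $\sigma$ is the surface tension and $m$ is a strictly positive mobility. The model is neither convex nor of gradient type. The proof rests on a convexity estimate for the renormalized Hamiltonian which is uniform in the field, the environment and the scale. This estimate also gives a logarithmic Sobolev inequality with a constant of the optimal order $N^2$.

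\section{Introduction and main result}

On large scales, a particle diffusing in a stationary random potential behaves like a Brownian motion with a reduced diffusivity; see \cite{KV86, KLO12}. Xu \cite{X17, X18} extended this theory to a string of unit length which solves a stochastic heat equation with a periodic or random nonlinear term. In \cite{X18}, $u(t)/\sqrt t$ is shown to be asymptotically Gaussian in the mean over the environment, and the question of almost sure statements is raised. Since the length of the string is fixed, only its centre of mass survives in that limit. To homogenize the equation itself, one has to let the domain grow with time and look for an effective partial differential equation.

For reversible interface dynamics, Spohn \cite{S93} predicted that the effective velocity is a mobility times the first variation of the surface energy. In two or more dimensions this was proved by Funaki and Spohn \cite{FS97} for convex interactions between height differences, with extensions in \cite{DNV, AD, D24}, and by Laslier and Toninelli \cite{LT} for a particular dynamics of lozenge tilings; see the survey \cite{T18}. In these models the current has a gradient structure and the mobility is explicit. A potential acting on the height itself destroys both this structure and convexity. In two dimensions it also produces the roughening transition. According to \cite{CW78, NG87}, the mobility is positive above the Kosterlitz--Thouless temperature, which at weak coupling means $\beta^2>8\pi$, and a flat interface is pinned below it.

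The rough phase is well studied in equilibrium \cite{FrS81, DH00, F12, BPR24, OAI26}. For its dynamics, Bauerschmidt and Bodineau \cite{BB20} found the order of the spectral gap in the hierarchical model. They identified convexity of the renormalized Hamiltonian at large fields as the obstacle on the Euclidean lattice. The logarithmic Sobolev inequalities of \cite{BB21, R26} concern the other side of the transition, namely the continuum limit of the massive model with $\beta^2<8\pi$.

In this article we prove that convexity for $\beta^2>8\pi$ and use it to derive Spohn's equation in almost every environment. We know of no earlier hydrodynamic limit for such a model in two dimensions, even without disorder.

We first fix the notation. Let $\Lambda=\{0,\ldots,N-1\}^2$ with periodic boundary conditions, and $\bT^2=\bR^2/\bZ^2$. The Euclidean structure of $\bR^\Lambda$ is written $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$; the latter also denotes the operator norm. The symbols $\nabla$ and $\Delta$ act on the space variable, on $\Lambda$ or on $\bT^2$. For a function $F$ on $\bR^\Lambda$, $DF$ is its gradient, $\partial_gF=\langle g,DF\rangle$ and $\partial F=\partial_\one F$, where $\one$ is the constant vector. We identify a vector with a step function on $\bT^2$ with cells of side $1/N$, and a continuous function $\psi$ on $\bT^2$ with the vector $(\psi(x/N))_x$.

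Given potentials $(V_x)_{x\in\bZ^2}$ and independent Brownian motions $W(x)$, consider
\begin{equation}\label{spde}
du_\tau(x)=\big[\Delta u_\tau(x)-V_x'(u_\tau(x))\big]d\tau+\sqrt2\,dW_\tau(x),\qquad x\in\Lambda.
\end{equation}
Put $\theta=2\pi/\beta$. Let $\cV$ be the set of $\theta$-periodic $C^2$ functions $v$ of mean zero such that $|v'|\le\eps$, $|v''|\le L$ and $v''$ is $L'$-Lipschitz. We assume the following. \vspace{0.5em}\\
\textbf{(A1)} $V_x\in\cV$ for every $x$. \vspace{0.3em}\\
\textbf{(A2)} The $V_x$ are independent and identically distributed under a law $\bQ$. \vspace{0.3em}\\
\textbf{(A3)} $\beta\ge\beta_0$, where $\beta_0^2>8\pi$. \vspace{0.5em}\\
The constants $L$ and $L'$ are arbitrary, and the $V_x$ may be deterministic. The drift in \eqref{spde} is $-DH$, where
$$H(\phi)=\frac12\|\nabla\phi\|^2+\sum_{x\in\Lambda}V_x(\phi_x).$$
The reversible measure $\mu\propto e^{-H}$ is a probability on $\bR^\Lambda/\theta\bZ\one$. We study the rescaled solution $h_N(t)=N^{-1}u_{N^2t}$. A \emph{solution} of
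\begin{equation}\label{pde}
\partial_th=m(\nabla h)\dv\sigma'(\nabla h)\ \text{ on }(0,\infty)\times\bT^2,\qquad h(0)=h_0,
\end{equation}
is a function with $h$, $\partial_th$ and $\nabla^2h$ square integrable on bounded time intervals, which satisfies \eqref{pde} almost everywhere.

\begin{thm}\label{main}
For all $\beta_0$, $L$ and small $\eta>0$ there is $\eps_0>0$ with the following property. Assume \textbf{(A1)} to \textbf{(A3)} with $\eps\le\eps_0$. Then there are deterministic functions $\sigma\in C^{1,1}(\bR^2)$ and $m\in C(\bR^2)$ with
$$\|\sigma''-\mathrm{Id}\|\le\eta,\qquad1-\eta\le m\le1,$$
such that \eqref{pde} has a unique solution $h$ for each $h_0\in C^2(\bT^2)$. For $\bQ$-almost every environment, if $\sup|h_N(0)-h_0|\to0$, then for every $t\ge0$
$$\|h_N(t)-h(t)\|_{L^2(\bT^2)}\to0\quad\text{in probability}.$$
Here $\sigma$ is the surface tension of Lemma \ref{laplace} and $m$ is given by \eqref{mobility} below. Unless the potentials vanish almost surely, $m<1$ everywhere.
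\end{thm}

Our second result determines the relaxation time, for all potentials at once.

\begin{thm}\label{lsi}
Assume \textbf{(A1)} and \textbf{(A3)} with $\eps\le\eps_0$. There is $C=C(\beta_0,L)$ such that
$$\Ent_\mu f^2\le CN^2\mu(\|Df\|^2)$$
for all $N\ge2$ and all $f$. The spectral gap of \eqref{spde} on $\bR^\Lambda/\theta\bZ\one$ is of exact order $N^{-2}$.
\end{thm}

\begin{rem}
The value $8\pi$ is the predicted threshold for a weak cosine potential; we do not prove pinning below it. For uniformly random phases the predicted threshold is $4\pi$ \cite{CO82}. Our estimates hold for the worst environment and do not reach the range $4\pi<\beta^2\le8\pi$. We also do not treat fluctuations around $h$.
\end{rem}

Section 2 contains the convexity estimate. It uses the Polchinski flow as in \cite{BB21}; positivity was combined with this flow in \cite{BD24}. Closely related devices are used by Radu \cite{R26} for $\beta^2<8\pi$: splitting off local terms of zero shift average, bounding the remaining Hessian by the gradient energy, and interpolating between two derivative bounds. There the flow is stopped before the coupling becomes large. Here it must be followed over unboundedly many scales, along which the shift-invariant part does not decay. We control that part by the comparison principle and a matrix maximum principle.

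Section 3 constructs the surface tension and the local equilibrium states, by cutting and gluing arguments in the spirit of \cite{FS97, KL14}. Section 4 studies the linearized equation, as in \cite{HS94, NS97, GOS01}. A Perron--Frobenius argument there takes the place of the characterization of closed forms in Varadhan's non-gradient method \cite{V93}. Section 5 proves Theorem \ref{main}; the conditioning on a coarse field used there is related to the two-scale method of \cite{GOVW09}. We end this section with three examples.

\begin{eg}
For $V_x(\phi)=z\cos(\beta\phi)$, \eqref{spde} is the dynamical sine-Gordon model on the lattice. The theorems apply for every $\beta^2>8\pi$ when $|z|$ is small.
\end{eg}

\begin{eg}
Let $v_x$ be i.i.d., $1$-periodic and uniformly bounded in $C^3$, and let $du=(\Delta u-v_x'(u))d\tau+\sqrt{2T}dW$. Then $u/\sqrt T$ solves \eqref{spde} with $\beta=2\pi\sqrt T$, $L=\sup|v_x''|$ and $\eps=T^{-1/2}\sup|v_x'|$. The theorems apply for large $T$, whatever the size of the $v_x$.
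\end{eg}

\begin{eg}
Suppose that the law of $V_0$ is invariant under shifts of the height, as in \cite{X18}; for instance, $V_x(\phi)=z\cos(\beta\phi+\alpha_x)$ with uniform phases. A tilt then does not change the law of the environment. Hence $\sigma(p)=\sigma(0)+|p|^2/2$, $m$ is constant, and the limit is $\partial_th=m\Delta h$ with $0<m<1$.
\end{eg}

\section{The renormalized Hamiltonian}

In this section the $V_x$ are arbitrary elements of $\cV$, and constants depend only on $\beta_0$ and $L$. Call a function $F$ on $\bR^\Lambda$ \emph{periodic} if it is invariant under the shift by $\theta\one$. Its \emph{neutral} and \emph{charged} parts are
\begin{equation}\label{parts}
\bar F(\vp)=\frac1\theta\int_0^\theta F(\vp+c\one)dc,\qquad\tilde F(\vp)=F(\vp)-\bar F(\vp)=\frac1\theta\int_0^\theta c\,\partial F(\vp+c\one)dc.
\end{equation}

Let $Z_r$ be a standard Brownian motion in $\bR^\Lambda$, with density $\gamma_r$. For $0\le s<r$ define
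$$e^{-H_r}=\gamma_r*e^{-H},\qquad\cR_{s,r}F=e^{H_r}\,\gamma_{r-s}*(e^{-H_s}F),\qquad\cR_r=\cR_{0,r}.$$
If $\phi$ has law $\mu$ and $\vp_r=\phi+Z_r$, then $\vp_r$ has law $\nu_r\propto e^{-H_r}$ and $\cR_{s,r}F(\vp)=\bE[F(\vp_s)\,|\,\vp_r=\vp]$. In particular $\cR_rF(\vp)=\mu_r^\vp(F)$, where $\mu_r^\vp\propto\exp(-H(\phi)-\|\phi-\vp\|^2/2r)$. Put $G_r=(1-r\Delta)^{-1}$ and $M_r=-\Delta G_r$. Differentiating the Gaussian integral gives
\begin{gather}
\dot H_r=\tfrac12\tr D^2H_r-\tfrac12\|DH_r\|^2,\qquad DH_r=\cR_{s,r}DH_s=M_r\vp+G_r\mu_r^\vp(V'),\label{polchinski}\\
D^2H_r=\frac1r-\frac1{r^2}\Cov(\phi,\phi)=M_r+G_r\big[\diag\mu_r^\vp(V'')-\Cov(V',V')\big]G_r,\label{hessian}
\end{gather}
where covariances refer to $\mu_r^\vp$ and $V'=(V_x'(\phi_x))_x$. When $s$ decreases, $\vp_s$ is a diffusion with drift $-DH_s$. Therefore
\begin{equation}\label{flow}
\partial_g\cR_{s,r}F(\vp)=\bE\big[\langle DF(\vp_s),Q_{s,r}g\rangle\,\big|\,\vp_r=\vp\big],
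\end{equation}
where $\frac d{ds}Q_{s,r}=D^2H_s(\vp_s)Q_{s,r}$ and $Q_{r,r}=\mathrm{Id}$. The main estimate is the following.

\begin{prop}\label{convexity}
There is $\delta=\delta(\beta_0)>0$ such that, for every $\eta>0$ and $\eps\le\eps_0(\beta_0,L,\eta)$, the following bounds hold for all $N$ and $\vp$. For $0<r\le1$, $\|D^2H_r-M_r\|\le\eta r^{-1/2}$. For $1\le r\le N^2$,
\begin{equation}\label{convex}
(1-\eta)M_r\le D^2\bar H_r\le(1+\eta)M_r,\qquad\|D^2\tilde H_r\|\le\eta r^{-1-\delta}.
\end{equation}
\end{prop}

The proof is a continuity argument in $r$. Let $\lambda_s$ be the least nonnegative number with $D^2H_s\ge-\lambda_s$ everywhere. Call $r\le N^2$ \emph{good} if
$$\int_0^r\lambda_sds\le\frac14\qquad\text{and}\qquad\sup_\vp\|D^2H_s-M_s\|\le\frac{\eta_0}s\quad\text{for all }s\le r,$$
where $\eta_0$ is fixed in Lemma \ref{contraction}. For good $r$ we have $\|Q_{s,r}\|^2\le2$. We need three lemmas.

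\begin{lem}\label{decay}
Let $r$ be good and $0\le s<r$. Let $\chi\in\bR^\Lambda$ vary by at most $1/(4\sqrt{r\vee1})$ along each edge, and let $e^{\pm\chi}$ act by multiplication. For all $\vp$,
\begin{align}
\Ent_{\mu_r^\vp}f&\le r\,\mu_r^\vp(\|Df\|^2/f),\label{lsi-r}\\
|\Cov(F,F')|&\le4r\sup\|e^\chi DF\|\,\sup\|e^{-\chi}DF'\|,\label{cov}\\
\|e^\chi D\cR_{s,r}F\|&\le4\sup\|e^\chi DF\|,\label{propagate}\\
\|D\cR_{s,r}F\|&\le Cr^{-1/2}\sup|F|\qquad\text{if }s\le r/2.\label{smooth}
\end{align}
\end{lem}

\begin{proof}
By \eqref{flow}, $\|D\cR_sf\|^2\le2\cR_sf\cdot\cR_s(\|Df\|^2/f)$. As in \cite{BB21}, insert this in
$$\Ent_{\mu_r^\vp}f=\frac12\int_0^r\cR_{s,r}\big(\|D\cR_sf\|^2/\cR_sf\big)(\vp)\,ds$$
to get \eqref{lsi-r}. So the Langevin generator $\cL'$ of $\mu_r^\vp$ has spectral gap at least $1/2r$.

Consider the self-adjoint operator $A=-\cL'-\Delta+V''+r^{-1}$ on $L^2(\mu_r^\vp;\bR^\Lambda)$. It satisfies $ADF=-D\cL'F$. We claim that $A\ge1/2r$ on all vector fields, not only on gradients. By the Feynman--Kac formula, $e^{-\tau A}$ preserves componentwise positivity. Since $\one=D\langle\one,\phi\rangle$ is a gradient, every vector field $X$ with components bounded by $1$ satisfies
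$$\mu_r^\vp\langle X,e^{-\tau A}X\rangle\le\mu_r^\vp\langle\one,e^{-\tau A}\one\rangle\le N^2e^{-\tau/2r}.$$
Thus the spectral measure of $X$ lies in $[1/2r,\infty)$, and the claim follows by density.

Conjugation by $e^\chi$ changes the symmetric part of $-\Delta$ by at most $4(\cosh b-1)\le1/4r$, where $b=1/(4\sqrt{r\vee1})$. Hence $\|e^\chi A^{-1}e^{-\chi}\|\le4r$. Now \eqref{cov} follows from the Helffer--Sj\"ostrand formula $\Cov(F,F')=\mu_r^\vp\langle A^{-1}DF,DF'\rangle$.

Given $\vp_r=\vp$, we have $\vp_s=(1-\frac sr)\phi+\frac sr\vp+\sqrt{s(1-s/r)}\,Z_1$ in law, with $\phi\sim\mu_r^\vp$ independent of $Z_1$. So
$$\partial_g\cR_{s,r}F=\frac sr\cR_{s,r}\partial_gF+\frac1r\Cov\big(\bE[F(\vp_s)|\phi],\langle g,\phi\rangle\big),$$
and \eqref{cov} gives \eqref{propagate}. Finally, $\partial_g\cR_{s,r}F$ is also $(r-s)^{-1}$ times the conditional covariance of $F(\vp_s)$ and $\langle g,\vp_s\rangle$. The latter has conditional variance at most $3r\|g\|^2$, which gives \eqref{smooth}.
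\end{proof}

The next lemma is the only place where the value $8\pi$ enters. For $r\ge1$ and a small constant $a>0$, let
$$\|F\|_{x,r}=\sqrt r\,\sup_\vp\big\|e^{a|\cdot-x|/\sqrt r}DF(\vp)\big\|.$$

\begin{lem}\label{contraction}
There are $\delta_0,\eta_0>0$, $a\in(0,1/16]$ and $K>2$, depending only on $\beta_0$, such that if $r\ge1$, $Kr$ is good and $F=\tilde F$, then
$$\|\cR_{r,Kr}F\|_{x,Kr}\le\tfrac12K^{-1-\delta_0}\|F\|_{x,r}.$$
\end{lem}

\begin{proof}
Write $\beta_0^2=8\pi(1+4\delta_0)$, and choose $a$ with $2a-(1-4a)(1+3\delta_0)\le-1-2\delta_0$. Let $\|F\|_{x,r}=1$. Then $|\partial F|\le C$ by the Cauchy--Schwarz inequality, and $|F|\le C$ by \eqref{parts}. We first show that, with $r'=Kr/2$,
\begin{equation}\label{sup}
\sup|\cR_{r,r'}F|\le K^{-1-3\delta_0}.
\end{equation}
Let $\zeta\in\bR^\Lambda$ equal $1$ within distance $\sqrt r\log^2K$ of $x$, vanish beyond distance $\sqrt{Kr}/2$, and be affine in $\log|\cdot-x|$ in between. As $K\to\infty$, uniformly in $r$,
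$$\|\nabla\zeta\|^2=\frac{4\pi+o(1)}{\log K},\qquad r\le\|\zeta\|^2\le\frac{CKr}{\log^2K},\qquad|\partial_{\one-\zeta}F|\le Ce^{-\frac a2\log^2K}.$$
Hence $b=\langle\zeta,M_r\zeta\rangle+\|\zeta\|^2/(r'-r)$ satisfies $1/K\le b\le(4\pi+o(1))/\log K$.

The kernel of $\cR_{r,r'}$ has density proportional to $\exp(-H_r-\|\cdot-\vp\|^2/2(r'-r))$. Disintegrate it along the lines $\{\vp'+\xi\zeta;\xi\in\bR\}$, taking $\vp'$ to be the mode on its line. Since $r$ is good, the second derivative in $\xi$ of the exponent is $-b$ up to a relative error $\eta_0K$. So, for fixed $K$, the law of $\xi$ is within total variation distance $o_{\eta_0}(1)$ of the centered Gaussian law of variance $1/b$. Under this Gaussian law, replace $F(\vp'+\xi\zeta)$ by $F(\vp'+\xi\one)$. The latter is $\theta$-periodic in $\xi$ with mean zero, and its Fourier series gives
$$|\cR_{r,r'}F|\le o_{\eta_0}(1)+C\sqrt Ke^{-\frac a2\log^2K}+C\sum_{n\ne0}e^{-n^2\beta^2/2b}.$$
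The last sum is at most $K^{-\beta_0^2/8\pi+o(1)}$. This proves \eqref{sup} for $K$ large and then $\eta_0$ small.

By \eqref{sup} and \eqref{smooth}, and by \eqref{propagate} respectively,
$$\sqrt{Kr}\,\|D\cR_{r,Kr}F\|\le CK^{-1-3\delta_0},\qquad\sqrt{Kr}\,\big\|e^{|\cdot-x|/4\sqrt{Kr}}D\cR_{r,Kr}F\big\|\le4\sqrt K.$$
H\"older's inequality with weights $1-4a$ and $4a$ gives $\|\cR_{r,Kr}F\|_{x,Kr}\le CK^{-1-2\delta_0}$. This is enough when $K$ is large.
\end{proof}

For $1\le r\le N^2$, divide $\Lambda$ into rectangular \emph{blocks} with sides between $\sqrt r/2$ and $2\sqrt r$. Put $d(B,B')=\dist(B,B')/\sqrt r$, and let $w_B$ be the mean of a vector $w$ on $B$. A \emph{direction in $B$} is a vector $g$ supported in $B$ with $\|g\|\le\sqrt r$. Below, $g,g',g''$ denote directions in $B,B',B''$.

\begin{lem}\label{blocks}
For each $c>0$ there is $C$ such that
\begin{equation}\label{block-poincare}
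\frac1r\sum_B\|1_B(w-w_B)\|^2+\sum_{B,B'}e^{-cd(B,B')}(w_B-w_{B'})^2\le C\langle w,M_rw\rangle.
\end{equation}
If $Y$ is a symmetric matrix with $Y\one=0$ and $|\langle g,Yg'\rangle|\le e^{-cd(B,B')}$ for all directions, then $-CM_r\le Y\le CM_r$.
\end{lem}

\begin{proof}
The left side of \eqref{block-poincare} is at most $C\|\nabla w\|^2$, by the Poincar\'e inequality on adjacent blocks. It is also at most $C\|w\|^2/r$. Use the first bound on the Fourier modes with $-r\Delta\le1$ and the second on the others.

Next write $w=w^0+w^1$ with $w^0=\sum w_B1_B$. Schur's test gives $|\langle w^1,Yw^1\rangle|\le C\|w^1\|^2/r$. Since $Y\one=0$,
\begin{align*}
\langle w^0,Yw^1\rangle&=\sum_{B,B'}(w_B-w_{B'})\langle1_B,Y1_{B'}w^1\rangle,\\
\langle w^0,Yw^0\rangle&=-\frac12\sum_{B,B'}(w_B-w_{B'})^2\langle1_B,Y1_{B'}\rangle.
\end{align*}
All three terms are bounded by a multiple of the left side of \eqref{block-poincare}.
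\end{proof}

\begin{proof}[Proof of Proposition \ref{convexity}]
Fix $N$. By \eqref{hessian}, $D^2H_r-M_r$ is bounded for bounded $r$, and it is a continuous function of $r>0$ and of $G_r\vp$ modulo $\theta\bZ^\Lambda$. So the good scales form an interval $(0,r_*]$. We prove the stated bounds on $(0,r_*]$ with $\eta=C\eps^{1/8}$. For small $\eps$ they are strictly stronger than the conditions defining a good scale, which forces $r_*=N^2$.

\emph{Step 1: scales $r\le1$.} By \eqref{cov},
$$|\Cov(V_x',V_y')|\le\min(\eps^2,4L^2e^{-|x-y|/4})\le C\eps e^{-|x-y|/8}.$$
Let $U$ be the Hamiltonian of $\mu_r^\vp$. Integration by parts gives $\mu_r^\vp(V_x'')=\mu_r^\vp(V_x'\partial_xU)$ and $\mu_r^\vp((\partial_xU)^2)=\mu_r^\vp(\partial_x^2U)\le4+L+1/r$. So \eqref{hessian} yields
\begin{equation}\label{initial}
|(D^2H_r-M_r)_{xy}|\le C\eps r^{-1/2}e^{-c|x-y|}.
\end{equation}
This is the first assertion. At $r=1$, Lemma \ref{blocks} gives $\pm(D^2\bar H_1-M_1)\le C\eps M_1$. Also, the $y$-derivative of $\cR_1V_x'$ is $\Cov(V_x',\phi_y)$, which is at most $\min(\sqrt2\eps,4Le^{-|x-y|/4})$ in absolute value. Hence $\|\cR_1V_x'\|_{x,1}\le C\eps^{1/2}$.

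\emph{Step 2: the charged part.} Let $f_{0,x}$ be the charged part of $\cR_1V_x'$, and let $f_{n+1,x}$ be the charged part of $\cR_{K^n,K^{n+1}}f_{n,x}$. We have $\partial H=\sum_xV_x'$, and $\partial H_r$ equals its own charged part. So \eqref{polchinski} gives, by induction, $\partial H_{K^n}=\sum_xf_{n,x}$. By Lemma \ref{contraction},
$$\|f_{n,x}\|_{x,K^n}\le C\eps^{1/2}K^{-n(1+\delta_0)}.$$
For $K^n\le r<K^{n+1}$, \eqref{propagate} shows that $\partial H_r=\sum_x\cR_{K^n,r}f_{n,x}$, with terms of norm $\|\cdot\|_{x,r}$ at most $C\eps^{1/2}r^{-1-\delta_0}$. Summing over $x$ costs a factor $Cr$. By \eqref{parts}, therefore,
$$|\partial_g\tilde H_r|\le e_r:=C\eps^{1/2}r^{-\delta_0}.$$

By \eqref{hessian} and \eqref{cov}, $|\partial_g\partial_{g'}\tilde H_r|\le Ce^{-cd(B,B')}$. Third and fourth derivatives of $H_r$ along directions are, up to sign, cumulants of the variables $\langle g,\phi\rangle/r$ under $\mu_r^\vp$. They are bounded by \eqref{lsi-r}, and so are those of $\tilde H_r$. Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ along lines, followed by geometric means, now gives with a smaller $c$
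\begin{equation}\label{derivatives}
|\partial_g\partial_{g'}\tilde H_r|\le Ce_r^{1/4}e^{-cd(B,B')},\qquad|\partial_g\partial_{g'}\partial_{g''}\tilde H_r|\le Ce^{-cd(B,B'')-cd(B',B'')}.
\end{equation}
Schur's test gives $\|D^2\tilde H_r\|\le Ce_r^{1/4}/r$. This is the second bound in \eqref{convex}, with $\delta=\delta_0/4$.

\emph{Step 3: the neutral part.} Averaging \eqref{polchinski} over constant shifts, we get
$$\tfrac d{dr}\bar H_r=\tfrac12\tr D^2\bar H_r-\tfrac12\|D\bar H_r\|^2+S_r,$$
where $S_r$ is the neutral part of $-\frac12\|D\tilde H_r\|^2$. Split the last norm into blocks $B''$, and note that $\|1_{B''}DF\|=r^{-1/2}\sup_{g''}\partial_{g''}F$. Then \eqref{derivatives} gives $|\partial_g\partial_{g'}S_r|\le Cr^{-1}e_r^{1/2}e^{-cd(B,B')}$. By Lemma \ref{blocks}, $\pm D^2S_r\le Cr^{-1}e_r^{1/2}M_r$. Define
$$\eta_r=C\eps+C\int_1^rs^{-1}e_s^{1/2}ds\le C\eps^{1/4}.$$

The matrix $X=D^2\bar H_r$ solves $\dot X=\bar\cL X-X^2+D^2S_r$, where $\bar\cL=\frac12\tr D^2-\langle D\bar H_r,D\rangle$ acts on each entry. Since $\dot M_r=-M_r^2$, the matrices $X^\pm=(1\pm\eta_r)M_r$ satisfy $\pm(\dot X^\pm+(X^\pm)^2)\ge\dot\eta_rM_r$. Hence $Y=\pm(X^\pm-X)$ satisfies
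$$\dot Y\ge\bar\cL Y-bY-Yb,\qquad b=\tfrac12(X+X^\pm),$$
in the sense of quadratic forms, and $Y\ge0$ at $r=1$ by Step 1. For fixed $N$, the matrices $b$ and $Y$ are bounded and the drift of $\bar\cL$ is Lipschitz. The matrix Feynman--Kac formula bounds $Y$ from below by an average of matrices congruent to its values at $r=1$. Thus $Y\ge0$, which is the first bound in \eqref{convex}.
\end{proof}

From now on $\eta$ is small and all $r\le N^2$ are good; the bounds of Theorem \ref{main} will be obtained with $C\eta$ in place of $\eta$. We record some consequences of Proposition \ref{convexity}. For $1\le s\le r\le N^2$,
\begin{gather}
|\tilde H_r|+|\partial H_r|\le CN^2r^{-1-\delta},\qquad\|Q_{0,r}\|\le1+C\eta,\label{conseq}\\
\|Q_{s,r}\psi-\psi\|\le C\big(s^{-\delta}\|\psi\|+\sqrt r\,\|\nabla\psi\|\big).\label{Qclose}
\end{gather}
The first bound follows from \eqref{parts} and $|\partial^2\tilde H_r|\le N^2\|D^2\tilde H_r\|$. For \eqref{Qclose}, write $Q_{s,r}\psi-\psi=-\int_s^rQ_{s,s'}D^2H_{s'}\psi\,ds'$ and use $\|D^2\bar H_{s'}\psi\|^2\le C\|\nabla\psi\|^2/s'$.

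\begin{proof}[Proof of Theorem \ref{lsi}]
Take $r=N^2$ in the identity $\Ent_\mu f=\nu_r(\Ent_{\mu_r^\vp}f)+\Ent_{\nu_r}\cR_rf$. The first term is controlled by \eqref{lsi-r}. The measure proportional to $e^{-\bar H_r}$ is the product of the uniform law on a circle of length $\theta N$ and a law on $\one^\perp$ whose Hamiltonian has Hessian at least $cN^{-2}$. Also $|\tilde H_r|\le C$. By the Bakry--\'Emery criterion and the Holley--Stroock lemma \cite[Chapter 5]{BGL14}, $\nu_r$ has logarithmic Sobolev constant $CN^2$. We conclude with $\|D\cR_rf\|^2/\cR_rf\le2\cR_r(\|Df\|^2/f)$.

For the upper bound on the gap, let $\psi$ be a lowest nonconstant Fourier mode and $r=cN^2$ with $c$ small. By \eqref{hessian} and Proposition \ref{convexity}, $\langle\psi,\phi\rangle$ has variance at least $r\|\psi\|^2/2$ under every $\mu_r^\vp$, and hence under $\mu$.
\end{proof}

\section{Surface tension and equilibrium states}

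Let $\Xi$ be the space of pairs $(V,\phi)\in\cV^{\bZ^2}\times\bR^{\bZ^2}$ modulo the shift of $\phi$ by $\theta\one$. Here $\cV$ carries the $C^2$ topology, in which it is compact. A \emph{local observable} is a bounded continuous function $F$ on $\Xi$ which depends on finitely many sites and is uniformly Lipschitz in $\phi$. Its translates are denoted by $F_x$. In a sum over a box, we put $F_x=0$ unless $F_x$ depends only on sites of the box. Only countably many observables will be needed, so we do not track the dependence of null sets on $F$.

For a square $U=z+\{0,\ldots,\ell-1\}^2$ with inner boundary $\partial U$, let
\begin{gather*}
H_U^F(\phi)=\frac12\sum_{\{x,y\}\text{ edge in }U}(\phi_x-\phi_y)^2+\sum_{x\in U}\big(V_x(\phi_x)+F_x\big),\\
\Gamma_U^F(p)=-\log\int\exp\Big(-H_U^F-4\sum_{x\in\partial U}\big(\phi_x-p\cdot(x-z)\big)^2\Big)d\phi.
\end{gather*}
We use three further partition functions.
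\begin{itemize}
\item $H_r^{\psi F}$ is defined like $H_r$, starting from $H+\sum_x\psi(x/N)F_x$.
\item $\cZ_{N,p}^F$ is the partition function of $H+\sum F_x$ on the \emph{twisted torus}, where $\phi=p\cdot x+\phi'$ with $\phi'$ periodic in $x$. For $F=0$ the Gibbs measure is denoted by $\mu_{N,p}$.
\item $\hat\cZ_\ell^F(q)=\int\exp(-H_U^F+\sum q\cdot\nabla\phi)d\phi$, with the sum over the edges in $U$.
\end{itemize}
The last two integrals are taken modulo $\theta\bZ\one$. In the variable $\phi'$, the twisted torus is the ordinary one with potentials $V_x(\cdot+p\cdot x)\in\cV$. So Section 2 applies to it.

\begin{lem}\label{laplace}
The limit $\sigma^F(p)=\lim_{\ell\to\infty}\ell^{-2}E_\bQ\Gamma_U^F(p)$ exists and is convex in $p$. It satisfies $|\sigma^F(p)-|p|^2/2|\le C_F$ and $|\sigma^F-\sigma^{F'}|\le\sup|F-F'|$. Put
$$\cE^{\psi F}(g)=\int_{\bT^2}\sigma^{\psi(X)F}(\nabla g)dX,\qquad\cE^{\psi F}_\kappa(k)=\min_{g\in H^1(\bT^2)}\Big\{\cE^{\psi F}(g)+\frac{\|g-k\|_{L^2}^2}{2\kappa}\Big\}.$$
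Then the following statements hold almost surely, the last two for each fixed $p$ and $q$.
\begin{itemize}
\item[(a)] For all continuous $\psi$ and all $\kappa>0$, with $r=\kappa N^2$, we have $N^{-2}H_r^{\psi F}(Nk)-\frac12\log(2\pi r)-\cE_\kappa^{\psi F}(k)\to0$, uniformly over step functions $k$ in bounded subsets of $L^2$.
\item[(b)] $-N^{-2}\log\cZ_{N,p}^F\to\sigma^F(p)$.
\item[(c)] $\limsup_{\ell\to\infty}\ell^{-2}\log\hat\cZ_\ell^F(q)\le\sup_p\{q\cdot p-\sigma^F(p)\}$.
\end{itemize}
\end{lem}

\begin{proof}
For a density $\rho$ let $\cG(\rho)$ be its mean energy plus $\int\rho\log\rho$. The minimum of $\cG$ over the densities carried by a set is minus the logarithm of the partition function restricted to that set. We write $\cG_U$ when the energy is $H_U^F$.

\emph{Step 1: gluing.} Let $g$ be continuous and piecewise affine, and fix $\ell$. Fill the regions where $Ng(\cdot/N)$ is affine with disjoint squares of side $\ell$ which avoid $\partial\Lambda$. This leaves $O(\ell N)$ sites, on which we put independent Gaussians with mean $Ng$ and variance $1$. On each square put, independently, the Gibbs measure defining $\Gamma_U^F(\nabla g)$. Raise it by a multiple of $\theta$, so that the affine function in its boundary term is within $\theta$ of $Ng$. Up to a constant per edge, the boundary terms dominate the energy of the edges leaving the squares. The resulting density therefore satisfies
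\begin{equation}\label{glue}
\cG(\rho)\le\sum_U\Gamma_U^F(\nabla g)+C(N^2/\ell+\ell N),\qquad\rho\big(\|\phi-Ng\|^2\big)\le C_\ell N^2.
\end{equation}
If $g=p\cdot X$ on the boundary of $[0,1]^2$, the first bound also holds for $\Gamma_\Lambda^F(p)$. For affine $g$ this shows that the limit $\sigma^F$ exists. For general such $g$ it gives $\sigma^F(p)\le\int\sigma^F(\nabla g)$, and taking fine laminates shows that $\sigma^F$ is convex. The two bounds on $\sigma^F$ follow by comparison with the Gaussian case and from the definition.

Changing one $V_x$ changes $\Gamma_U^F$ by a bounded amount. By Azuma's inequality and the Borel--Cantelli lemma, almost surely and for all rational $p$, $\ell^{-2}\Gamma_U^F(p)\to\sigma^F(p)$ uniformly over the squares $U\subset\Lambda$ with $\ell\ge cN$. Likewise the sum in \eqref{glue} obeys the law of large numbers. It is enough to treat rational step functions $\psi$ and a countable dense set of $g$. Letting $N\to\infty$ and then $\ell\to\infty$ in \eqref{glue}, we obtain the upper bounds on the free energies in (a) and (b). In (b), the constant mode costs only $O(\log N)$.

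\emph{Step 2: cutting.} Let $\rho$ be a density on $\bR^U$, and let $\alpha$ be affine with slope $p$ and $\alpha(z)\in\theta\bZ$. We claim that for every $n\ge2$ and large $\ell$,
\begin{equation}\label{cut}
\Gamma_U^F(p)\le\cG_U(\rho)+\frac Cn\Big(\rho(\|\nabla\phi\|^2)+(1+|p|^2)\ell^2\Big)+\frac{Cn^4}{\ell^2}\rho(\|\phi-\alpha\|^2).
\end{equation}
Take nested squares $U\supset U_1\supset\cdots\supset U_{n+1}$ with consecutive boundaries at distance about $\ell/4n^2$. For some $j\le n$, the edges meeting $U_j\setminus U_{j+1}$ carry at most a fraction $C/n$ of $\rho(\|\nabla\phi\|^2)$. Let $\zeta$ equal $1$ on $U_{j+1}$ and $0$ outside $U_j$, with $|\nabla\zeta|\le Cn^2/\ell$. Keep $\phi$ on $U_{j+1}$. Elsewhere replace it by $\alpha+\zeta(\phi-\alpha)$ plus independent standard Gaussians.

The entropy of the new field is at least that of the marginal $\rho'$ of $\rho$ on $U_{j+1}$. Its energy outside $U_{j+1}$, including the boundary term, is bounded by the two error terms in \eqref{cut}. Finally, integrating out the sites of $U\setminus U_{j+1}$ along a spanning forest gives $\cG_{U_{j+1}}(\rho')\le\cG_U(\rho)+C\ell^2/n$. This proves \eqref{cut}.

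\emph{Step 3: lower bounds.} In (a), it suffices to treat a weakly convergent sequence $k_N$, after subtracting $\|k_N\|_{L^2}^2/2\kappa$ from both sides. In each of the three cases, most of the mass lies where $\|\nabla\phi\|^2\le CN^2$ and $\|\phi/N\|_{L^2}\le C$. These sets of step functions are asymptotically compact in $L^2$. Cover them by finitely many small balls, and condition on the heaviest ball. Along a subsequence, we obtain densities $\rho_N$ whose free energy is minimal up to $o(N^2)$, with $\|\nabla\phi\|^2\le CN^2$ and $\phi/N\to g\in H^1$ uniformly on their supports.

Divide $\Lambda$ into squares $U$ of side about $\gamma N$. Dropping the edges between them and using subadditivity of entropy, we get $\cG(\rho_N)\ge\sum_U\cG_U(\rho_N|_U)-o(N^2)$. Apply \eqref{cut} in each square, with $\alpha$ the affine approximation of $Ng$ whose slope is a rational approximation of the mean of $\nabla g$. By Poincar\'e's inequality, the last terms in \eqref{cut} add up to $n^4o_\gamma(1)N^2$ as $N\to\infty$. Letting $\gamma\to0$ and then $n\to\infty$, we obtain
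$$\liminf N^{-2}\cG(\rho_N)\ge\int\sigma^{\psi F}(\nabla g).$$
The quadratic term in (a) and the linear term in (c) pass to the limit. In (b), Jensen's inequality gives $\int\sigma^F(\nabla g)\ge\sigma^F(p)$. The three statements follow.
\end{proof}

We write $\sigma$, $\cE$ and $\cE_\kappa$ when $F=0$.

\begin{lem}\label{tension}
$\sigma\in C^{1,1}$ and $\|\sigma''-\mathrm{Id}\|\le\eta$.
\end{lem}

\begin{proof}
By (a) and \eqref{convex}, $\cE_\kappa(g+w)+\cE_\kappa(g-w)-2\cE_\kappa(g)$ lies between $1-\eta$ and $1+\eta$ times $\langle w,-\Delta(1-\kappa\Delta)^{-1}w\rangle_{L^2}$. Letting $\kappa\to0$ gives the same bounds for $\cE$, with $\|\nabla w\|_{L^2}^2$. Take $g$ with slope $p$ on a ball, and let $w$ be a fine laminate in that ball with slopes $\pm q$. We find that $\sigma(p+q)+\sigma(p-q)-2\sigma(p)$ lies between $(1-\eta)|q|^2$ and $(1+\eta)|q|^2$.
\end{proof}

\begin{prop}\label{states}
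For each $p$ there is a translation invariant and ergodic probability $\pi_p$ on $\Xi$ with the following properties. For every local observable $F$, almost surely, $N^{-2}\sum_x\mu_{N,p}(F_x)\to\pi_p(F)$. The map $p\mapsto\pi_p(F)$ is continuous, and
\begin{equation}\label{derivative}
\sigma^{\lambda F}(p)=\sigma(p)+\lambda\pi_p(F)+o(\lambda)\quad\text{as }\lambda\to0,\text{ uniformly in }p.
\end{equation}
\end{prop}

\begin{proof}
We work on the twisted torus, write $\mu=\mu_{N,p}$ and put $S=\sum_xF_x$. Then $\|DS\|\le CN$. All constants in the first two steps are independent of $p$ and of the environment.

\emph{Step 1.} We show that for large $r\le N^2$,
\begin{equation}\label{mermin}
|\partial\cR_rS|\le CN^2/\sqrt{\log r}.
\end{equation}
Let $r=s^{1+\delta}$ and $f_x=\cR_sF_x$. By \eqref{flow} and \eqref{Qclose},
$$\partial\cR_rS=\sum_x\cR_{s,r}\partial f_x+O(N^2s^{-\delta}).$$
Let $\zeta$ be the logarithmic cutoff around $x$ between the radii $s^{1/2+\delta/8}$ and $s^{1/2+\delta/4}$. By \eqref{propagate}, $|\partial_{\one-\zeta}f_x|\le C/s$. Let $U$ be the Hamiltonian of the kernel of $\cR_{s,r}$. By \eqref{convex},
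$$\partial_\zeta^2U\le2\|\nabla\zeta\|^2+Cs^{-1-\delta}\|\zeta\|^2\le C/\log s.$$
Integrating by parts twice, $|\cR_{s,r}\partial_\zeta f_x|\le\sup|F|\,(\cR_{s,r}\partial_\zeta^2U)^{1/2}$. This proves \eqref{mermin}.

\emph{Step 2.} By \eqref{lsi-r} and Herbst's argument, $\log\cR_re^{\lambda S}\le\lambda\cR_rS+Cr\lambda^2N^2$. By \eqref{mermin}, $\cR_rS$ is within $CN^2/\sqrt{\log r}$ of its neutral part $S^0$. By \eqref{conseq}, the logarithm of the density of $\nu_r$ with respect to $\bar\nu_r\propto e^{-\bar H_r}$ is at most $CN^2r^{-1-\delta}$.

Write $S^0=\sum_BS_B^0$, where $S_B^0$ is the neutral part of $\cR_r\sum_{x\in B}F_x$. By \eqref{propagate}, $\|e^{\dist(\cdot,B)/4\sqrt r}DS_B^0\|\le C\sqrt r$. Since $\partial_wS_B^0=\partial_{w-w_B\one}S_B^0$, the Cauchy--Schwarz inequality and \eqref{block-poincare} give
$$|\partial_wS^0|\le C\sqrt r\sum_B\big\|e^{-\dist(\cdot,B)/4\sqrt r}(w-w_B\one)\big\|\le CN\sqrt r\,\langle w,M_rw\rangle^{1/2}.$$
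As $D^2\bar H_r\ge M_r/2$, the Bakry--\'Emery criterion in the metric $M_r$ on $\one^\perp$ shows that $S^0$ is sub-Gaussian under $\bar\nu_r$, with variance proxy $CrN^2$. Altogether, for $\lambda>0$,
$$\log\mu(e^{\lambda S})+\log\mu(e^{-\lambda S})\le CN^2\big(r\lambda^2+\lambda/\sqrt{\log r}+r^{-1-\delta}\big).$$
With $r=\lambda^{-1/(1+\delta/2)}$ the bracket is $o(\lambda)$.

By Lemma \ref{laplace}(b), the concave function $\lambda\mapsto\sigma^{\lambda F}(p)$ is thus differentiable at $0$, uniformly in $p$. Its derivative, which we call $\pi_p(F)$, is continuous in $p$ and is the limit of $N^{-2}\mu(S)$. Since
\begin{equation}\label{energy}
\mu_{N,p}(\|\nabla\phi\|^2)\le C(1+|p|^2)N^2,
\end{equation}
the averages of $\mu_{N,p}$ over translations and over $\bQ$ are tight. So $\pi_p$ is a translation invariant probability on $\Xi$.

\emph{Step 3: ergodicity.} Let $c=\pi_p(F)$, $q=\sigma'(p)$ and $F^\ell=|\ell^{-2}\sum_{x\in U}F_x-c|$, where $U$ is a square of side $\ell$. Tile the twisted torus with translates of $U$, and let $S'$ be the sum of $\ell^2F^\ell$ over the tiles. By Jensen's inequality, $\lambda\mu(S')\le\log\mu(e^{\lambda S'})$.

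In the last integral insert the factor $\exp(\sum q\cdot\nabla\phi-N^2q\cdot p)$, which equals $1$. Then decouple the tiles. Use the edges of a spanning tree of tiles to sum over their relative shifts by $\theta\bZ$, and bound the weight of every other edge between tiles by $e^{|q|^2/2}$. In each tile use $e^{|y|}\le e^y+e^{-y}$. Averaging over the position of the tiling and letting $N\to\infty$, we get
$$\lambda\pi_p(F^\ell)\le\sigma(p)-q\cdot p+\ell^{-2}E_\bQ\log\sum_\pm e^{\pm\lambda c\ell^2}\hat\cZ_\ell^{\pm\lambda F}(q)+\frac{C}\ell.$$
By \eqref{derivative} and Lemma \ref{tension},
$$\sup_{p'}\{q\cdot p'-\sigma^{\pm\lambda F}(p')\}=q\cdot p-\sigma(p)\mp\lambda c+o(\lambda).$$
So Lemma \ref{laplace}(c) gives $\limsup_\ell\lambda\pi_p(F^\ell)=o(\lambda)$. Hence the ergodic averages of every local observable converge to a constant.
\end{proof}

\section{The environment process}

Let $\cP_\tau$ be the semigroup of \eqref{spde}, on an ordinary or twisted torus, and $\cL$ its generator. Let $Y_s$ be an independent random walk with generator $\Delta$. For a vector field $X$ define
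\begin{equation}\label{FK}
(\cT_\tau X)_x(\phi)=\bE_{\phi,x}\Big[\exp\Big(-\int_0^\tau V_{Y_s}''(u_s(Y_s))ds\Big)X_{Y_\tau}(u_\tau)\Big].
\end{equation}
Then $\cT_\tau=e^{-\tau A}$ with $A=-\cL-\Delta+V''$, and $D\cP_\tau=\cT_\tau D$. Let $D^*$ be the adjoint of $D$ in $L^2(\mu)$. Bochner's identity
$$\mu\langle X,AX\rangle=\mu\big((D^*X)^2\big)+\frac12\sum_{x,y}\mu\big((\partial_xX_y-\partial_yX_x)^2\big)$$
shows that $\cT_\tau$ is a self-adjoint contraction. Also $D^*\cT_\tau=\cP_\tau D^*$, and pointwise $\|\cT_\tau X\|^2\le e^{2L\tau}\cP_\tau\|X\|^2$.

We need a second vector field, which carries a displacement at scale $r$ down to the microscopic scale. For $\psi\in\bR^\Lambda$ put
$$J_r\psi(\phi)=\bE[Q_{0,r}\psi],\quad\text{where $Q$ is computed along }\vp_s=\phi+Z_s.$$
By \eqref{flow}, for every $F$ with bounded periodic gradient,
\begin{equation}\label{Jdual}
\mu\langle J_r\psi,DF\rangle=\nu_r(\partial_\psi\cR_rF).
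\end{equation}
For periodic $F$ we may integrate by parts on the right, which gives
\begin{equation}\label{Jdiv}
D^*(J_r\psi)(\phi)=\bE\,\partial_\psi H_r(\phi+Z_r).
\end{equation}
Write $J=J_{N^2}\one$. By \eqref{conseq} and \eqref{Qclose},
\begin{equation}\label{Jbound}
\|J\|\le(1+C\eta)N,\qquad\|J-J_s\one\|\le CNs^{-\delta}\quad(1\le s\le N^2).
\end{equation}

\begin{defn}
A sequence of vector fields $X=X^N$ with $\|X\|\le CN$ is \emph{quasi-local} if, for each $\gamma>0$, there is a local observable $F$ such that
$$\sum_x|X_x-F_x|^2\le\gamma(N^2+\|\nabla\phi\|^2)$$
for all large $N$, all twists $p$, and all $V$ and $\phi$.
\end{defn}

By \eqref{energy}, these observables converge in $L^2(\pi_p)$ as $\gamma\to0$. We denote the limit again by $X$. For quasi-local $X$ and $X'$, Proposition \ref{states} gives
\begin{equation}\label{inner}
N^{-2}\mu_{N,p}\langle X,X'\rangle\to\pi_p(XX'),
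\end{equation}
and the limit is continuous in $p$.

Equation \eqref{spde} has Lipschitz coefficients, so it can be solved on $\bZ^2$ for $\pi_p$-almost every initial state. The \emph{environment process} is the pair $(V,u_s)$ seen from $Y_s$. It is a Markov process on $\Xi$. Let $T_\tau$ be its Feynman--Kac semigroup with potential $V_0''(\phi_0)$; this is \eqref{FK} on $\bZ^2$ with $x=0$.

\begin{lem}\label{local}
The field $J$ is quasi-local. If $X$ is quasi-local, then so is $\cT_\tau X$, and its limit is $T_\tau X$. The measure $\pi_p$ is reversible for \eqref{spde}, and $T_\tau$ is a self-adjoint contraction semigroup on $L^2(\pi_p)$.
\end{lem}

\begin{proof}
By \eqref{Jbound}, it suffices to treat $J_r\one$ for fixed $r$. By \eqref{cov} and \eqref{initial}, the entries of $D^2H_s$, $s\le r$, are at most $Cs^{-1/2}e^{-c|x-y|}$, with constants depending on $r$. So $J_r\one$ is bounded and is uniformly approximated by a truncation of the Dyson series for $Q_{0,r}$. In the truncation we keep finitely many terms, bounded distances $|x-y|$, and values of $s$ bounded away from $0$.

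It remains to approximate a single entry $(x,y)$. By \eqref{hessian}, this entry depends on $(V,\vp)$ only through the shifted potentials $\hat V_z=V_z(\cdot+(G_s\vp)_z)$. Deform these linearly inside the convex set $\cV$. The derivative of an expectation along the deformation is an explicit term plus a sum of covariances, which \eqref{cov} controls. So the entry changes by at most $C\sum_ze^{-c|z-x|}\|\hat V_z-\hat V_z^{\mathrm{new}}\|_{C^2}$.

We may therefore delete the potentials outside a large ball around $x$. What remains is a finite-dimensional Gaussian integral, which converges uniformly as $N\to\infty$. In the shifts we may also replace $G_s$ by a symmetric, finitely supported probability kernel. Such a kernel fixes affine functions, and the error in $\ell^2$ is a small multiple of $\|\nabla\vp\|$. Averaging over $Z$ produces the required local observable.

For the second claim, note that $\cP_\tau\|\nabla\phi\|^2\le C_\tau(N^2+\|\nabla\phi\|^2)$. So we may assume $X_x=F_x$ with $F$ local. Delete the edges leaving a box of radius $R$ around $x$, and stop $Y$ near the boundary of this box. This makes \eqref{FK} a local observable. By Gronwall's inequality in a weighted norm, the error is at most
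$$o_R(1)+C_\tau\sum_{|z-x|\ge R-1}e^{-|z-x|}\int_0^\tau\bE|\nabla u_s(z)|ds.$$
This is small in the required sense, and the same estimate holds on $\bZ^2$. The argument also applies to $\cP_\tau F_x$. Symmetry and contractivity now pass to the limit by \eqref{inner}.
\end{proof}

As $\tau\to\infty$, $T_\tau$ converges strongly to the projection $\Pi$ onto its fixed vectors. We define the mobility by
\begin{equation}\label{mobility}
m(p)=\pi_p\big((\Pi1)^2\big)=\lim_{\tau\to\infty}\bE_{\pi_p}\exp\Big(-\int_0^\tau V_{Y_s}''(u_s(Y_s))ds\Big).
\end{equation}
This is a linear response formula: $m(p)$ is the fraction of an infinitesimal uniform lift of the interface which survives for all time. The next proposition is the fluctuation-dissipation relation of the model.

\begin{prop}\label{fd}
The function $m$ is continuous and $1-C\eta\le m\le1$. For $a_1,a_2\in\bR$,
\begin{equation}\label{rankone}
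\lim_{\tau\to\infty}\pi_p\Big(\big(T_\tau(a_1J+a_2)\big)^2\Big)=\frac{(a_1+m(p)a_2)^2}{m(p)}.
\end{equation}
If $m(p)=1$ for some $p$, then the potentials vanish almost surely.
\end{prop}

\begin{proof}
First, $\Pi$ has rank at most one. If $f$ is fixed by $T_\tau$, then so is $|f|$, because $T_\tau$ is a positivity preserving contraction. Hence $f_+$ and $f_-$ are fixed. Since $V''$ is bounded, the zero set of a nonnegative fixed vector is invariant for the environment process. The semigroup of this process is the product of two commuting self-adjoint Markov semigroups, one for $u$ and one for the walk. So the zero set is invariant under the walk, that is, under translations. By ergodicity it has measure $0$ or $1$. Thus every nonzero fixed vector has a strict sign, and two such vectors cannot be orthogonal.

Next we show that $\pi_p(J\,T_\tau1)=1$. On the twisted torus let $F=\cP_\tau\langle\one,\cdot\rangle$, so that $DF=\cT_\tau\one$. As $\langle\one,\Delta u\rangle=0$, we have $|F-\langle\one,\phi\rangle|\le\tau\eps N^2$. Take $r=N^2$. Since $\cR_r\phi=\vp-rDH_r$,
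$$\cR_rF=\langle\one,\vp\rangle+F',\qquad F'=-r\partial H_r+\cR_r(F-\langle\one,\cdot\rangle).$$
The function $F'$ is periodic, and $|F'|\le C_\tau N^2$ by \eqref{conseq}. By \eqref{Jdual} and \eqref{conseq},
$$\mu_{N,p}\langle J,\cT_\tau\one\rangle=N^2+\nu_r(F'\partial H_r)=N^2+O(N^{2-2\delta}).$$
The claim follows from \eqref{inner}.

Therefore $\pi_p(\Pi J\cdot\Pi1)=1$. So $\Pi$ has rank one, $m>0$ and $\Pi J=m^{-1}\Pi1$. This gives \eqref{rankone}. It also gives $1/m=\pi_p((\Pi J)^2)\le(1+C\eta)^2$. Both $m$ and $1/m$ are decreasing limits of continuous functions of $p$, namely $\pi_p((T_\tau1)^2)$ and $\pi_p((T_\tau J)^2)$. Both are thus upper semicontinuous, and $m$ is continuous.

If $m(p)=1$, then $T_\tau1=1$, and so $V_0''(\phi_0)=0$ almost surely under $\pi_p$. The conditional law of $\phi_0$ given everything else is inherited from the torus and has a positive density. Hence $V_0\equiv0$.
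\end{proof}

\section{Hydrodynamic limit for $u_{N^2t}/N$}

We first show that \eqref{pde} has at most one solution. The usual theory of viscosity solutions does not apply directly, since we do not know that $\sigma''$ is continuous.

\begin{prop}\label{unique}
If $\eta$ is small and $h_0\in C^2(\bT^2)$, then \eqref{pde} has at most one solution.
\end{prop}

\begin{proof}
A solution satisfies $|\partial_th-\Delta h|\le C\eta|\nabla^2h|$ almost everywhere. So $\partial_th=\tr(a\nabla^2h)$ for a measurable symmetric matrix $a$ with $|a-\mathrm{Id}|\le C\eta$. By maximal regularity for the heat equation and a Neumann series, this linear Cauchy problem is uniquely solvable in both $W_2^{2,1}$ and $W_5^{2,1}$. Hence $h\in W_5^{2,1}$, and $h$ and $\nabla h$ are continuous. The same perturbation gives interior $W_5^{2,1}$ estimates in terms of the supremum norm; see \cite[Chapter VII]{Li96}.

Suppose that two solutions satisfy $\sup(h-h')>0$ on $[0,\bar t]$, and view them as periodic functions on $\bR^2$. For small $\gamma>0$ and then small $\alpha>0$, the function
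$$h(t,x)-h'(s,y)-\frac{|x-y|^2+|t-s|^2}{2\alpha}-\gamma t$$
has a maximum at a point with $t_0,s_0>0$. Put $p=(x_0-y_0)/\alpha$ and, for $t\le0$,
$$h_\rho(t,x)=\rho^{-2}\big[h(t_0+\rho^2t,x_0+\rho x)-h(t_0,x_0)-\rho\,p\cdot x\big].$$
Define $h_\rho'$ in the same way at $(s_0,y_0)$. Maximality gives
$$h_\rho\le C(|x|^2+|t|),\qquad h_\rho'\ge-C(|x|^2+|t|),\qquad h_\rho'-h_\rho+\gamma t\ge0.$$
The nonnegative function $C(|x|^2+|t|)-h_\rho$ vanishes at the origin, and it solves a uniformly parabolic non-divergence equation with bounded right side. By the Krylov--Safonov Harnack inequality \cite[Chapter VII]{Li96}, it is bounded on compact subsets of $\{t<0\}$, uniformly in $\rho$. The same holds for $h_\rho'$.

By the interior estimates, along a sequence $\rho\to0$, the functions $h_\rho$ and $h_\rho'$ converge weakly in $W_{5,\mathrm{loc}}^{2,1}$, and their gradients converge locally uniformly. We may also assume that $\rho^{-1}(\sigma'(p+\rho\xi)-\sigma'(p))$ converges locally uniformly to a Lipschitz, strongly monotone map $b(\xi)$. As $m$ is continuous, both limits $\hat h$ and $\hat h'$ solve $\partial_tv=m(p)\dv b(\nabla v)$ on $\{t<0\}$.

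Thus $w=\hat h'-\hat h+\gamma t$ is nonnegative and solves $\partial_tw-\dv(\hat a\nabla w)=\gamma$ on $(-\infty,0)\times\bR^2$, with $\hat a$ bounded and uniformly elliptic. Compare $w$ with the solution in $(-S,0)\times\{|x|<R\}$ that has zero initial and boundary values. By Aronson's Gaussian bounds \cite{A68}, that solution tends to $\gamma(t+S)$ as $R\to\infty$. So $w(-1,0)\ge\gamma(S-1)$ for every $S$, which is impossible.
\end{proof}

Now fix an environment in which Lemma \ref{laplace}(a) holds for $F=0$ and for the products of the local observables approximating $\cT_\tau J$ and $\cT_\tau\one$, $\tau\in\mathbb N$. Fix also $h_0$ and a time horizon $\bar t$.

Equation \eqref{spde} preserves order and commutes with the shift by $\theta\one$. So two solutions driven by the same noise satisfy $\sup|u_\tau-u_\tau'|\le\sup|u_0-u_0'|+\theta$. We may therefore assume that $u_0=Nh_0+Z_1$. The law of $u_0$ modulo $\theta\bZ\one$ then has entropy at most $CN^2$ relative to $\mu$. Let $f_t$ be the density at time $N^2t$, and $I_N(t)=\mu(\|Df_t\|^2/f_t)$. Entropy dissipation and the entropy inequality give
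\begin{equation}\label{apriori}
\int_0^\infty I_N(t)dt\le C,\qquad\sup_\tau\bE\|\nabla u_\tau\|^2\le CN^2.
\end{equation}

For a bounded vector field $X$ we have $\mu(f^2(D^*X-\|X\|^2))\le\mu(\|Df\|^2)$. By the Feynman--Kac bound \cite[Appendix 1.7]{KL99}, the exponential of the time integral of $D^*X-\|X\|^2$ thus has mean at most $1$ in equilibrium, also when $X$ depends on time. The entropy inequality yields, for any finite family $X^1,\ldots,X^n$ of time-dependent fields,
\begin{equation}\label{key}
\bE\max_i\int_0^{\bar t}\big(D^*X_t^i-\|X_t^i\|^2\big)(u_{N^2t})dt\le C+N^{-2}\log n.
\end{equation}
The constant $C$ does not depend on the fields.

For smooth $\psi$, we have $D^*\psi=\partial_\psi H$, and \eqref{spde} gives
\begin{equation}\label{ito}
N^{-3}\langle\psi,u_{N^2t'}-u_{N^2t}\rangle=-\int_t^{t'}N^{-1}\partial_\psi H(u_{N^2s})ds+O_{L^2}(N^{-1}).
\end{equation}
Apply \eqref{key} to the fields $\pm|t'-t|^{-1/2}N^{-1}\psi1_{[t,t']}$. It shows that the left side of \eqref{ito} has first absolute moment at most $C_\psi(|t'-t|^{1/2}+N^{-1})$. Together with \eqref{apriori}, this gives a modulus of continuity $\omega$ such that, uniformly in $t,t'\le\bar t$,
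\begin{equation}\label{modulus}
\bE\|h_N(t')-h_N(t)\|_{L^2}\le\omega(|t'-t|)+o(1).
\end{equation}
So $h_N$ is tight in $L^1(0,\bar t;L^2)$. Pass to a subsequence and a coupling for which $h_N\to h$ almost surely in this space. Then $\bE\int\|\nabla h\|_{L^2}^2dt<\infty$.

\begin{lem}\label{le}
For each observable $F$ above and each continuous $\psi(t,X)$,
$$\bE\int_0^{\bar t}\Big|N^{-2}\sum_x\psi(t,x/N)F_x(u_{N^2t})-\int_{\bT^2}\psi\,\pi_{\nabla h}(F)dX\Big|dt\to0.$$
\end{lem}

\begin{proof}
Fix $\kappa\le1$ and put $r=\kappa N^2$, $\lambda=\sqrt\kappa$ and $S=\sum_x\psi F_x$. Let $k_N=(u_{N^2t}+Z_r)/N$. It is bounded in $L^2$ in probability and, for almost every $t$, converges weakly to $h(t)$ in probability. By \eqref{lsi-r}, the entropy of the law of $u_{N^2t}$ given $k_N$, relative to $\mu_r^{Nk_N}$, has mean at most $rI_N(t)$.

Put $\Psi_\kappa=\lambda^{-1}(\cE_\kappa-\cE_\kappa^{-\lambda\psi F})$. This functional is bounded, and it is weakly continuous on bounded sets. By Lemma \ref{laplace}(a), $\log\mu_r^{Nk}(e^{\lambda S})=\lambda N^2(\Psi_\kappa(k)+o(1))$ on bounded sets. The entropy inequality therefore gives, uniformly in $t$,
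$$\bE\big(N^{-2}S-\Psi_\kappa(k_N)\big)_+\le\sqrt\kappa\,I_N(t)+o(1).$$

Let $k\in H^1$. By uniform convexity of $\sigma$, the minimizers defining $\cE_\kappa(k)$ and $\cE_\kappa^{-\lambda\psi F}(k)$ both converge to $k$ in $H^1$ as $\kappa\to0$. The number $\Psi_\kappa(k)$ lies between the values of $\lambda^{-1}(\cE-\cE^{-\lambda\psi F})$ at these two minimizers. So $\Psi_\kappa(k)\to\int\psi\,\pi_{\nabla k}(F)$ by \eqref{derivative}. Integrate in $t$, use \eqref{apriori}, and let $N\to\infty$ and then $\kappa\to0$. This controls the positive part of the difference in the lemma. Replacing $\psi$ by $-\psi$ controls the negative part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi_1,\psi_2\in C_c^\infty((0,\bar t)\times\bT^2)$, $\tau\in\mathbb N$, $\kappa\le1$ and $r=\kappa N^2$. We evaluate \eqref{key} on fields of the form
$$X_t=N^{-1}\cT_\tau\big(J_r\psi_1(t)+\psi_2(t)\big).$$

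\emph{The quadratic term.} For fixed $s$, the kernels of $J_s$ and $\cT_\tau$ decay exponentially. So they commute with multiplication by a smooth function, up to $O(1/N)$ at each site. By \eqref{Qclose}, we may replace both $J_r$ and $J_{N^2}$ by $J_s$ with $s$ large. Hence, uniformly in $\phi$,
$$\|X_t\|=N^{-1}\|\psi_1\cT_\tau J+\psi_2\cT_\tau\one\|+O_\tau(\sqrt\kappa)+o(1).$$
By Lemmas \ref{local} and \ref{le} and by \eqref{apriori}, $\int\|X_t\|^2dt$ converges in mean, up to an error $O_\tau(\sqrt\kappa)$, to
\begin{equation}\label{quadratic}
\iint\pi_{\nabla h}\Big(\big(T_\tau(\psi_1J+\psi_2)\big)^2\Big)dXdt.
\end{equation}
Here $\psi_1(t,X)$ and $\psi_2(t,X)$ are treated as constants under $T_\tau$.

\emph{The linear term.} By \eqref{Jdiv}, $D^*X_t=\cP_\tau F_t$, where
$$F_t(\phi)=N^{-1}\bE\,\partial_{\psi_1}H_r(\phi+Z_r)+N^{-1}\partial_{\psi_2}H(\phi).$$
We first remove $\cP_\tau$. By Proposition \ref{convexity}, $\|DF_t\|\le C$. So the variables $\cP_\tau F_t(u_{N^2t})-F_t(u_{N^2t+\tau})$ are centered and have variance at most $C_\tau$. They are orthogonal when $N^2|t-t'|>\tau$, and hence their integral over $t$ is $O(1/N)$ in $L^2$. By \eqref{polchinski}, $|\partial_tF_t|\le C(N+\|\nabla\phi\|/N)$, so shifting the time variable by $\tau/N^2$ costs $O(\tau/N)$ in mean. We may thus replace $\int D^*X_t\,dt$ by $\int F_t(u_{N^2t})dt$.

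By It\^o's formula, as in \eqref{ito}, the second term of $F_t$ contributes $\iint h\,\partial_t\psi_2$ in the limit. For the first term, note that $k\mapsto N^{-2}H_r(Nk)$ has second derivative at most $C/\kappa$ in norm on $L^2$. So Lemma \ref{laplace}(a) implies convergence of first derivatives, uniformly on bounded sets:
$$N^{-1}\partial_{\psi_1}H_r(Nk)-\int\nabla\psi_1\cdot\sigma'(\nabla g_\kappa(k))\,dX\to0,$$
where $g_\kappa(k)$ is the minimizer defining $\cE_\kappa(k)$. Both terms grow at most linearly in $\|k\|_{L^2}$, and the integral is weakly continuous in $k$. The added noise $Z_r/N$ is bounded in $L^2$ and tends weakly to zero. Therefore, in probability,
\begin{equation}\label{linear}
\int D^*X_t\,dt\to\iint\big[\nabla\psi_1\cdot\sigma'(\nabla g_\kappa(h))+h\,\partial_t\psi_2\big]dXdt.
\end{equation}

\emph{Conclusion.} Insert \eqref{quadratic} and \eqref{linear} in \eqref{key}, for a finite family of pairs $(\psi_1,\psi_2)$ which contains $(0,0)$. The maximum is then nonnegative, so Fatou's lemma applies. Let $N\to\infty$. Next let $\kappa\to0$, so that $g_\kappa(h)\to h$ in $L^2(0,\bar t;H^1)$. Then let $\tau\to\infty$, using \eqref{rankone}. Finally let the family increase to a dense set. We obtain
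$$\bE\sup_{\psi_1,\psi_2}\iint\Big[\nabla\psi_1\cdot\sigma'(\nabla h)+h\,\partial_t\psi_2-\frac{(\psi_1+m(\nabla h)\psi_2)^2}{m(\nabla h)}\Big]dXdt\le C.$$
In particular the supremum is almost surely finite.

Taking $\psi_1=0$ shows that $\partial_th\in L^2$. Taking $\psi_2=0$ shows that $\dv\sigma'(\nabla h)\in L^2$, and then $\nabla^2h\in L^2$ by difference quotients and Lemma \ref{tension}. After integration by parts, the supremum extends to all $\psi_1,\psi_2\in L^2$. Choose $\psi_1=-m(\nabla h)\psi_2$. The quadratic term vanishes, and we find that
$$\iint\psi_2\big[m(\nabla h)\dv\sigma'(\nabla h)-\partial_th\big]dXdt$$
is bounded over all $\psi_2\in L^2$. Hence the bracket is zero. By \eqref{modulus}, $h(0)=h_0$.

Every limit point is therefore a solution of \eqref{pde} on $[0,\bar t]$. This proves existence, and by Proposition \ref{unique} the whole sequence converges in probability to the same deterministic function. As $h$ is continuous in time, \eqref{modulus} gives convergence at each fixed $t$. The stated properties of $\sigma$ and $m$ are Lemma \ref{tension} and Proposition \ref{fd}.
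\end{proof}

\end{document}
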